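\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{propA}{Proposition A.1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cN}{\mathcal N}
\newcommand{\Int}{\operatorname{int}}

\title[$\sigma$-finite invariant measures]{$\sigma$-finite invariant measures without conditions on the critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It will be shown that every $C^3$ interval map with non-flat critical points which is conservative, or has a dense orbit, preserves a $\sigma$-finite measure equivalent to Lebesgue measure. Nothing is assumed about the critical orbits. In particular, Martens' conjecture that some conservative quadratic map has no $\sigma$-finite absolutely continuous invariant measure is false.

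Non-flatness cannot be omitted. We construct an ergodic conservative $C^\infty$ unimodal map with negative Schwarzian derivative which has no such measure.
\end{abstract}

\maketitle

\section{Introduction}

A map without an absolutely continuous invariant probability measure may still preserve a non-zero $\sigma$-finite absolutely continuous measure, an \emph{acim} for short. Some maps have no acim at all. The first example is due to Ornstein [O]. Later examples are smooth circle diffeomorphisms ([Ka]), $C^1$ expanding circle maps ([BH], [AB]), and all $C^3$ multicritical circle homeomorphisms without periodic points ([FG]).

For smooth interval maps the existence theorems restrict the critical orbits. Extending work of Hofbauer and Keller [HK], Martens [M1] found an acim for every $C^3$ map which has finitely many critical points, negative Schwarzian derivative and a dense orbit, and whose critical orbits lie in a closed invariant null set. He conjectured that there are conservative quadratic maps without an acim. His method has been generalized, see for example [SU], but it needs a region on which all inverse branches have bounded distortion. Al-Khal, Bruin and Jakobson ([ABJ], see also [BJ]) constructed quadratic maps with a dense critical orbit whose acim is infinite on every interval. To our knowledge the conjecture has remained open.

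We will disprove it. Let $X$ be a compact interval or the circle, with Lebesgue measure $\lambda$. Denote by $\cN(X)$ the class of $C^3$ maps $f:X\to X$ with finitely many critical points, all \emph{non-flat}. This means that near a critical point $c$ we have $f(x)=f(c)\pm|\phi(x)|^\ell$, where $\ell\ge2$, $\phi$ is a $C^3$ diffeomorphism with $\phi(c)=0$, and the sign may depend on the side of $c$.

\begin{thmA}
Let $X$ be an interval and $f\in\cN(X)$. Let $C$ be the conservative part of $f$, and $D$ the set of points of $\bigcap_n f^n(X)$ which never enter $C$. Then $f$ preserves a $\sigma$-finite measure equivalent to $\lambda|(C\cup D)$, and every acim vanishes outside $C\cup D$. In particular:
\begin{itemize}
\item[1)] if $f$ is conservative, it has an acim equivalent to $\lambda$;
\item[2)] $f$ has an acim iff $\bigcap_n f^n(X)$ is not a single point.
\end{itemize}
\end{thmA}

So every quadratic map $ax(1-x)$ with $1<a\le4$ has an acim. In the setting of Martens' theorem we get

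\begin{thmB}
Let $f\in\cN(X)$ have a dense orbit. If $X$ is the circle, assume also that $f$ has negative Schwarzian derivative and is not a homeomorphism. Then $f$ has an acim equivalent to $\lambda$.
\end{thmB}

Homeomorphisms have to be excluded because of [FG]. Martens' theorem also allows flat critical points. For those his condition on the critical orbits cannot be dropped.

\begin{thmC}
There is a $C^\infty$ unimodal map with negative Schwarzian derivative and a flat critical point which is ergodic and conservative and has no acim.
\end{thmC}

The smoothness in Theorems A and B is that of [M1]. We do not know whether $C^2$ suffices.

Our measures are obtained in the classical way, by spreading the invariant probability of an induced Markov map along orbits. The result is either $\sigma$-finite or infinite on every set of positive measure ([ABJ]). In section 2 we give a general criterion which excludes the second case and needs no estimate on the inducing time. In section 3 we verify it. The tools there are nice intervals ([M2]), Yoccoz's notion of children, and an induced map of the kind used in [PR] and [RS]. Theorems A and B follow in section 4, and section 5 contains the example. The dissipative part, which is elementary, is treated in the appendix.

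We write $|B|=\lambda(B)$ for intervals, $g_*\mu(A)=\mu(g^{-1}A)$, and $Sf$ for the Schwarzian derivative.

\section{A criterion for $\sigma$-finiteness}

In this section $f:X\to X$ is any measurable map. Let $J\subset X$ and $\tau:J\to\{1,2,\dots\}$ be measurable. Assume that $F=f^\tau$ maps $J$ into itself and preserves a probability measure $\nu$. Put
$$
S_A(x)=\#\{0\le i<\tau(x):f^i(x)\in A\},\qquad \mu(A)=\int_J S_A\,d\nu .
$$
Since $S_{f^{-1}A}-S_A=1_A\circ F-1_A$, the measure $\mu$ is $f$-invariant.

The criterion involves a \emph{depth} $d(x)$ of the excursion from $x$ to $F(x)$, and \emph{holes} $H_r$. An excursion of depth at most $r$ ends soon after falling into $H_r$.

\begin{theorem}\label{crit}
Suppose there are a measurable function $d:J\to\{0,1,\dots\}$, measurable sets $H_r\subset J$ and an integer $a\ge1$ such that
\begin{itemize}
\item[h1)] $\nu\{d>r\}=O(r^{-s})$ for every $s$;
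\item[h2)] $\sum_r\nu\{y:F^n(y)\notin H_r\text{ for all }0\le n<r^a\}<\infty$;
\item[h3)] for all large $r$: if $d(x)\le r$ and $f^j(x)\in H_r$, then $\tau(x)\le j+r^a$.
\end{itemize}
Then $\mu$ is $\sigma$-finite.
\end{theorem}

\begin{proof}
Let $G_r$ be the set of $y\in J$ for which there is $n<r^a$ with
$$
F^n(y)\in H_r\quad\text{and}\quad d(F^k(y))\le\sqrt r\ \text{ for }0\le k<n .
$$
By h1, h2 and the invariance of $\nu$ we have $\sum_r\nu(J\setminus G_r)<\infty$. For large integers $R\ge 2$ and $T$ consider
$$
A=\{y\in J:f^j(y)\in H_R\text{ for some }j\le T\}\cap\bigcap_{r\ge R}G_r .
$$
By the Borel--Cantelli Lemma these countably many sets cover $\nu$-almost all of $J$. We will show that $\mu(A)<\infty$.

Let $t(r)=\sup\{S_A(x):d(x)\le r\}$, with $\sup\emptyset=0$. By h3, an excursion of depth at most $R$ ends within $T+R^a$ steps of its first visit to $A$. So $t(R)\le T+R^a=:t_0$.

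Let $r>R$ be an integer, $d(x)\le r$, and let $y=f^i(x)$ be the first visit of the excursion to $A$. Take $n$ as in the definition of $G_r$. By h3 the excursion ends at most $r^a$ steps after the orbit reaches $F^n(y)$. Hence
$$
S_A(x)\le\sum_{k<n}S_A(F^k(y))+r^a,\qquad\text{so}\qquad t(r)\le r^a\,t(\lfloor\sqrt r\rfloor)+r^a .
$$
Induction gives $t(r)\le t_0r^{4a}$ for all $r\ge1$. Therefore
$$\mu(A)\le t_0\int(1+d)^{4a}\,d\nu<\infty .$$

For $\nu$-almost every $x$ the point $F(x)$ lies in one of the sets $A$. So $\mu$ is carried by the sets $f^{-n}(A)$, and these have finite measure by invariance.
\end{proof}

\section{The induced map}

This section is devoted to the proof of

\begin{proposition}\label{main}
Let $f\in\cN(M)$. If $M$ is the circle, assume that $Sf<0$ and that $f$ is not a homeomorphism. If the points with dense orbit form a set of positive measure, then $f$ is conservative and has an acim equivalent to $\lambda$.
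\end{proposition}

For intervals $B\subset T$, where $T\setminus B$ has components $L$ and $R$, the cross-ratio is $|T||B|/(|L||R|)$. A diffeomorphism between intervals is a \emph{$\kappa$-map} if it multiplies all cross-ratios by at least $\kappa>0$. We use the following known results for maps in $\cN$.

\begin{itemize}
\item[k1)] ([MS, IV.1, IV.2]) A diffeomorphism with negative Schwarzian derivative is a $1$-map. There is $\kappa=\kappa(f)$ such that every diffeomorphism $f^n|T$ with $T,\dots,f^{n-1}(T)$ pairwise disjoint is a $\kappa$-map.
\item[k2)] ([SV]; [Ko] in the unimodal case) Let $c$ be a critical point of an interval map, not in the basin of a periodic attractor. Then $c$ has a neighbourhood $U$ such that $Sf^{n+1}(x)<0$ whenever $f^n(x)\in U$ and $Df^{n+1}(x)\ne0$.
\item[k3)] ([BC], [AK], [CM]) If a map of the interval or circle has a dense orbit and is not a circle homeomorphism, its periodic points are dense.
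\end{itemize}

An \emph{end} of an open interval $W$ is a subinterval having an endpoint in common with $W$. A set $G$ is \emph{$\delta$-thick} in $W$ if $\lambda(G\cap B)\ge\delta|B|$ for every end $B$. Thickness can be pulled back without any Koebe space.

\begin{lemma}\label{thick}
Let $g:W\to(0,1)$ be a $\kappa$-map with inverse $\gamma$.
\begin{itemize}
\item[1)] For $x<y$ we have $|\gamma'(x)|(1-x)^2\ge\kappa^2|\gamma'(y)|(1-y)^2$. The symmetric inequality holds at the other endpoint.
\item[2)] If $G$ is $\delta$-thick in $(0,1)$, then $g^{-1}(G)$ is $\frac14\kappa^2\delta^2$-thick in $W$.
\end{itemize}
Furthermore, for $f\in\cN$ there is a constant $C_0$ such that
\begin{itemize}
\item[3)] if $f(W')\subset W$, $f(\partial W')\subset\partial W$ and $G$ is $\delta$-thick in $W$, then $f^{-1}(G)$ is $\delta/C_0$-thick in $W'$.
\end{itemize}
\end{lemma}

\begin{proof}
1) This is the one-sided Koebe inequality. The point $\gamma(y)$ divides $T=\gamma((x,1))$ into parts of lengths $a=|\gamma((x,y))|$ and $b$. Let $B$ shrink to $\gamma(y)$, and then let $B$ grow to $\gamma((x,y))$. This gives
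$$
|\gamma'(y)|\le\frac{ab\,(1-x)}{\kappa(a+b)(y-x)(1-y)},\qquad
|\gamma'(x)|\ge\frac{\kappa\, a(a+b)(1-y)}{b\,(1-x)(y-x)} .
$$
Divide the second inequality by the first.

2) By symmetry we only consider ends $\gamma((0,s))$. By 1), the function $|\gamma'(x)|(1-x)^2$ lies between $\kappa^2\chi$ and $\chi$ for some non-increasing $\chi$. Write $\chi$ as a superposition of indicators of intervals $(0,s)$. It then suffices to prove
$$
\int_{G\cap(0,s)}\frac{dx}{(1-x)^2}\ge\frac{\delta^2}4\int_0^s\frac{dx}{(1-x)^2}=\frac{\delta^2s}{4t},\qquad t=1-s .
$$
The left side is at least $\delta s$, which is enough if $t\ge\delta/2$. If $t<\delta/2$, then $G$ has measure at least $2t$ in $(1-2t/\delta,1)$. So it has measure at least $t$ in $(1-2t/\delta,s)$, where the integrand is at least $\delta^2/4t^2$.

3) Non-flatness gives $\sup_B|Df|\le C_0|f(B)|/|B|$ for all intervals $B$. If $B$ is an end of $W'$, then $f(B)$ is an end of $W$. Hence $\delta|f(B)|\le\lambda(B\cap f^{-1}G)\sup_B|Df|$.
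\end{proof}

Fix $f$ as in Proposition \ref{main}. If $M$ is the circle put $X=M$. Otherwise extend $f$ to a map in $\cN(X)$, where $X\supset M$ and $f(\partial X)\subset\partial X$. In doing so we enlarge $M$ only beyond those endpoints whose orbit meets $\Int M$. Such an endpoint is not periodic. Otherwise its cycle would contain an interior point mapped to $\partial M$, hence a critical point, and would be attracting.

So $M$ is a neighbourhood in $X$ of each of its periodic points. Because of the dense orbit, none of them attracts, even from one side. Apply k2 to a turning point in $\Int M$, or use $Sf<0$ on the circle. We get an open interval $U\subset\Int M$, with no critical point in its closure, such that
\begin{equation}\label{schw}
Sf^{n+1}(x)<0\quad\text{whenever } f^n(x)\in U\text{ and }Df^n(x)\ne0 .
\end{equation}
A neutral fixed point of a map with negative Schwarzian derivative attracts from at least one side. So all periodic points in $U$ are hyperbolic repelling.

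Given an open interval $I$, a \emph{pull-back of order} $n\ge0$ is a component $W$ of $f^{-n}(I)$. It is \emph{regular} if $f^n:W\to I$ is a diffeomorphism.

\begin{lemma}\label{I}
There is an open interval $I$ with $\overline I\subset U$ such that
\begin{itemize}
\item[1)] $f^n(\partial I)\cap\overline I=\emptyset$ for all $n\ge1$;
\item[2)] each endpoint of $I$ is mapped, with non-zero derivative, to a repelling periodic point;
\item[3)] every open interval in $M$ contains the closure of a regular pull-back.
\end{itemize}
\end{lemma}

\begin{proof}
First we show that the preimages of a periodic point $z\in U$ are dense in $M$. Let $B\subset M$ be an open interval. It contains a periodic point, so the dense set $\bigcup f^n(B)$ is a finite union of intervals. Its complement $Z$ in $M$ is finite and backward invariant. As $f(M)=M$, the set $Z$ consists of cycles without other preimages in $M$. No other orbit can accumulate on a repelling cycle of this kind. So $z\notin Z$.

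Choose periodic points $z,p,p'\in U$ on different cycles, none of them on a critical orbit. Let $N\subset U$ be an interval around $z$ which misses the cycles of $p$ and $p'$, and which is contracted to $z$ by an inverse branch. Choose preimages of $p$ and $p'$ in $N$, and let $Z$ and $Z'$ be their finite, disjoint orbits. Let $I\subset N$ be a component of $X\setminus(Z\cup Z')$ with one endpoint in $Z$ and one in $Z'$. These endpoints are not periodic, so 1) and 2) hold. The inverse branch gives regular pull-backs converging to $z$. No preimage of $z$ is critical, and 3) follows.
\end{proof}

Property 1) implies that the pull-backs are \emph{nested}: if $W$ and $W'$ intersect and have orders $n<n'$, then $\overline{W'}\subset W$. Indeed, $f^{n'}$ maps $\partial W$ outside $\overline I$. The maximal pull-backs of positive order inside $I$ are the \emph{return domains}.

Fix a regular pull-back $J$, of order $n_0$, with $\overline J\subset I$. The \emph{core} of a regular pull-back $W$ of order $n\ge1$ is $W\cap f^{-n}(J)$. It is a pull-back of order $n+n_0$, and we call $n$ a \emph{good time} for its points. For $x\in X$ let $\tau(x)\le\infty$ be the first good time, and put $F=f^\tau$ on $J$.

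The branches of $F$ are the maximal cores in $J$, and each is mapped diffeomorphically onto $J$. Their closures lie in $J$ and their union is dense, so there are at least two of them. The branches of $F^k$ are again cores. On a regular pull-back write $f^n=(f|I)^{-1}\circ f^{n+1}$. By \eqref{schw} this is a $\kappa$-map with a uniform $\kappa$. By Lemma \ref{thick}(1), all branches of all $F^k$ have distortion bounded by one constant $K$.

A \emph{child} of a critical point $c$ is a pull-back $Y\ni c$, of order $m$, such that the pull-back of order $m-1$ containing $f(Y)$ is regular. List the children of $c$ as $Y_1(c)\supset Y_2(c)\supset\cdots$, with orders $m_1(c)<m_2(c)<\cdots$. The list may be finite or empty. Define
$$
d(x)=\sup\{r:f^j(x)\in Y_r(c)\text{ for some }c\text{ and some }0\le j<\tau(x)\},
$$
with $\sup\emptyset=0$. Let $b$ be the number of critical points. The main estimate is

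\begin{lemma}\label{tail}
There is $\theta<1$ with $\lambda\{d\ge r\}=O(\theta^r)$.
\end{lemma}

For its proof we need many points which quickly reach a good time.

\begin{lemma}\label{escape}
There are $\delta>0$ and $L$ such that for every $Q\subset I$ with $\#Q\le b$ there is a $\delta$-thick set $G\subset I$ with the following property. Every $z\in G$ lies in a return domain disjoint from $Q$, and has a good time $k$ with $\#\{0<j\le k:f^j(z)\in I\}\le L$.
\end{lemma}

\begin{proof}
Let $a\in\partial I$, let $f^e(a)$ be periodic, and let $q$ be twice its period. The equation $f^{e+q}\circ\chi=f^e$ defines near $a$ an orientation preserving contraction $\chi$ fixing $a$. Take a small end $N$ of $I$ at $a$, with $f^j(N)\cap I=\emptyset$ for $1\le j\le e+q$. Inside $N$, the map $\chi$ sends return domains to return domains and cores to cores, and it does not change the number of visits to $I$.

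Choose $b+1$ return domains $R_i$ with closures in $N$, and a core $V_i\subset R_i$ in each. For every $n\ge0$ some $\chi^n(R_i)$ is disjoint from $Q$. Put the corresponding $\chi^n(V_i)$ into $G$, and do the same at the other endpoint. The iterates of $\chi$ have bounded distortion, so $|\chi^n(V_i)|$, $|\chi^n(N)|$ and $|\chi^{n+1}(N)|$ are uniformly comparable. Hence $G$ is $\delta$-thick with $\delta$ independent of $Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}]
Fix $c$ and drop it from the notation. Let $x$ enter $Y_r$ for the first time at $n\ge0$. For $0\le j\le n+m_r$ let $P_j$ be the pull-back of order $n+m_r-j$ containing $f^j(x)$. Thus $P_n=Y_r$ and $P_{n+m_r}=I$.

The intervals $P_0,\dots,P_n$ are pairwise disjoint, because $P_i\subset P_j$ with $i<j\le n$ would give $f^{i+n-j}(x)\in Y_r$. So all points of $P=P_0$ have first entry time $n$, and these \emph{entry domains} $P$ are pairwise disjoint. Call $P$ \emph{active} if it contains a point $x$ with $n<\tau(x)$. Let $D_r$ be the union of the active entry domains of $Y_r$. By nestedness $D_{r+1}\subset D_r$. It suffices to find $\delta'>0$ with
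\begin{equation}\label{step}
\lambda(P\setminus D_{r+1})\ge\delta'|P|
\end{equation}
for all entry domains $P$ of $Y_r$ with $r\ge\max(L,n_0)$. We may assume that $Y_{r+1}$ exists.

Let $Q$ consist of the points $f^{n+m_r-j}(c')$ with $c'\in P_j$ critical. There are no critical points in $P_j$ for $j>n$. So $\#Q\le b$, and $f^{m_r}(c)\in Q$. Take $G$ from Lemma \ref{escape} and put
$$G_P=P\cap f^{-(n+m_r)}(G).$$
The chain $P_0\to\dots\to I$ consists of at most $b$ steps through critical points and at most $b+1$ diffeomorphic stretches. The last stretch is a regular pull-back, and k1 applies to the others. By Lemma \ref{thick}, $\lambda(G_P)\ge\delta'|P|$ with a uniform $\delta'>0$.

It remains to show that $G_P$ misses $D_{r+1}$. Let $y\in G_P$, let $k$ be the good time of $z=f^{n+m_r}(y)$ given by Lemma \ref{escape}, and put $t=n+m_r+k$. The regular pull-back of order $k$ around $z$ misses $Q$. So $t$ is a good time for $y$.

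\smallskip
\noindent\emph{Claim. $f^j(y)\notin Y_{r+1}$ for $0\le j<t$.}
\smallskip

For $j<n$ this is clear. The set $f^{m_r}(Y_{r+1})$ lies in the return domain containing $f^{m_r}(c)\in Q$, and $z$ does not. This settles $j=n$.

For $n<j<t$ the point $f^j(y)$ lies in a regular pull-back of order $t-j$. This pull-back does not contain $c$, so it does not contain $Y_{r+1}$. If $f^j(y)\in Y_{r+1}$, nestedness therefore gives $t-j>m_{r+1}$. Applied to $P_j$, which has order less than $m_{r+1}$, the same argument excludes $n<j<n+m_r$. So $j\ge n+m_r$. But then the orbit of $y$ visits $I$ at the $r+1>L$ times $j+m_1,\dots,j+m_{r+1}$, all between $n+m_r$ and $t$. This contradicts the choice of $k$ and proves the claim.

Suppose that $y$ lies in an entry domain $P'$ of $Y_{r+1}$ with entry time $n'$. By the claim $n'\ge t$, so $P'$ has order $n'+m_{r+1}\ge t+n_0$. Hence $P'$ lies in the core around $y$ with good time $t$. Thus $\tau\le t\le n'$ on $P'$, and $P'$ is not active. We proved \eqref{step}.
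\end{proof}

Next we construct the holes. At most $br$ children are involved in excursions of depth at most $r$, so a backward path with about $\log r$ branchings can avoid all of them.

\begin{lemma}\label{hole}
For each $r\ge2$ there is a branch $H_r$ of an iterate $F^{k_r}$, on which $F^{k_r}=f^{\ell_r}$, such that $k_r\le\ell_r=O(\log r)$ and
$$
d(x)\le r,\ f^j(x)\in H_r\quad\Longrightarrow\quad\tau(x)\le j+\ell_r .
$$
\end{lemma}

\begin{proof}
Fix two branches $\alpha,\beta$ of $F$, and let $u$ be the least integer with $2^u>br$. The itineraries formed by $u$ blocks $\alpha\beta$ or $\beta\alpha$ define $2^u$ branches of $F^{2u}$. They are the cores of pairwise disjoint regular pull-backs of the same order $\ell_r=u(\tau(\alpha)+\tau(\beta))$. One of these pull-backs, $W$, contains none of the at most $br$ points
$$
f^{m_i(c)-\ell_r}(c),\qquad c\text{ critical},\quad i\le r,\quad m_i(c)>\ell_r .
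$$
Let $H_r$ be its core.

Let $d(x)\le r$ and $f^j(x)\in H_r$. We may assume $j<\tau(x)$. Pull $W$ back along $x,\dots,f^j(x)$. Suppose that we meet a critical point, and let $j'<j$ be the largest time at which this happens. The pull-back around $f^{j'}(x)$ is then a child $Y_i(c)$, with $m_i(c)=j-j'+\ell_r$ and $i\le d(x)\le r$. But $f^{j-j'}(c)\in W$, contrary to the choice of $W$. So $j+\ell_r$ is a good time for $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\Delta\subset J$ be the set of points whose orbit is dense in $M$. It has positive measure. By Lemma \ref{tail} almost every $x\in\Delta$ has finite depth. Its orbit visits every $H_r$, so $\tau(x)<\infty$ by Lemma \ref{hole}, and $F(x)\in\Delta$. Hence all iterates of $F$ are defined almost everywhere on $\Delta$.

By bounded distortion the branches of $F^k$ shrink exponentially. Considering those around a density point of $\Delta$, we get $\lambda(J\setminus\Delta)=0$. So $F$ is defined almost everywhere on $J$, has full branches, and its iterates have distortion at most $K$. A weak limit of the averages of $F^k_*(\lambda|J)/|J|$ is an $F$-invariant probability $\nu$ with density between $1/(K|J|)$ and $K/|J|$.

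We check the conditions of Theorem \ref{crit}, after discarding a null set. Lemma \ref{tail} gives h1 and Lemma \ref{hole} gives h3. For some constant $C_1$,
$$\frac{|H_r|}{K|J|}\ge K^{-1}(\sup|Df|)^{-\ell_r}\ge r^{-C_1}.$$
By bounded distortion, the points $y$ with $F^{ik_r}(y)\notin H_r$ for all $0\le i<n$ have measure at most $(1-r^{-C_1})^n|J|$. Taking $n=\lfloor r^a/k_r\rfloor$ with $a\ge C_1+2$ gives h2.

So $\mu$ is an acim, and $\mu\ge\nu$. As we saw in Lemma \ref{I}, the images $f^n(J)$ cover $M$ up to a finite set. Thus for every $E\subset M$ of positive measure some $f^{-n}(E)\cap J$ has positive measure. This shows that $\mu(E)>0$. By Poincar\'e recurrence for $F$, it also shows that $E$ is not wandering.
\end{proof}

\section{Applications to maps of the interval and the circle}

We need the classification of attractors ([SV], see also [BJL, sections 1 and 2.2]).

\begin{itemize}
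\item[k4)] Let $X$ be an interval and $f\in\cN(X)$. For almost every $x$, the set $\omega(x)$ is a periodic orbit, or one of finitely many Cantor sets of measure zero, or one of finitely many cycles of intervals in which almost every orbit is dense.
\end{itemize}

Two simple remarks will be used. First, $\cN(X)$ is closed under composition. Indeed, let $\pi(x)=\pm|x|^\ell$ be $C^3$ and let $\phi$ be a $C^3$ diffeomorphism fixing $0$. Then $|\phi(\pi(x))|=|x\,k(\pi(x))|^\ell$ with $k(y)=|\phi(y)/y|^{1/\ell}$. The function $k$ is $C^2$ and $yk'''(y)\to0$ as $y\to 0$, so $x\,k(\pi(x))$ is $C^3$.

Second, countably many acims, with densities $h_i$, can be \emph{combined}. Choose $\epsilon_i>0$ with $\lambda\{\epsilon_ih_i>2^{-i}\}<2^{-i}$. Then $\sum\epsilon_ih_i$ is finite almost everywhere, so it is the density of an acim.

\begin{proof}[Proof of Theorem A]
Almost every $x\in C$ lies in $\omega(x)$. By k4, $C$ is contained, up to a null set, in the union of the sets $\{f^q(x)=x\}$ and finitely many cycles of intervals with almost every orbit dense.

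On $\{f^q(x)=x\}$ the map $f^q$ is conservative and preserves $\mu=\lambda$. On an interval $M$ of such a cycle, of period $q$, Proposition \ref{main} shows that $f^q$ is conservative and preserves a $\sigma$-finite measure $\mu$ equivalent to $\lambda|M$. In both cases $\sum_{j<q}f^j_*\mu$ is $f$-invariant, and its density is finite almost everywhere because $f$ is finite-to-one. Combining these measures we get one equivalent to $\lambda|C$.

Proposition A.1 supplies the measure on $D$, and shows that every acim vanishes outside $C\cup D$. For 2), note that $C\cup D\subset\bigcap f^n(X)$ up to a null set, with equality if $\lambda(C)=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If the dense orbits have positive measure, apply Proposition \ref{main}. Otherwise we will show that $\lambda(C)=0$. As $f$ is onto, Proposition A.1 then gives the measure.

The fixed points of $f^n$ are isolated. Otherwise two of them would bound an interval mapped monotonically onto itself, which the dense orbit forbids. So there are only countably many periodic points.

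Almost every orbit avoids some open interval with rational endpoints. The set $\Lambda$ of points whose orbit avoids a given open interval is compact, invariant and nowhere dense. On the interval, k4 shows that the recurrent points of $\Lambda$ form a null set. On the circle, cut at a point outside $\Lambda$. The restriction of $f$ to a small neighbourhood of $\Lambda$ extends to an interval map in $\cN$, and k4 applies again. Hence $\lambda(C)=0$.
\end{proof}

\section{A unimodal map without an acim}

As in [O] and [Ka], we force a hypothetical invariant density to be arbitrarily large on sets of definite measure. Our map is a limit of maps with shrinking plateaus. Each time a piece of the plateau is given up, we can choose where its mass goes.

A \emph{plateau map} is an even $C^\infty$ map $f:[-2,2]\to\mathbb R$ such that
\begin{itemize}
\item[p1)] $f$ equals a constant $v$ on $P=[-\rho,\rho]$, $\rho>0$, and $Df<0$ on $(\rho,2]$;
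\item[p2)] $u=|Df|^{-1/2}$ satisfies $u''>0$ on $(\rho,2]$, and $u(x)=\alpha e^{\beta/(x-\rho)}$ near $\rho$ for some $\alpha,\beta>0$;
\item[p3)] $f$ has $C^1$ distance less than $\epsilon_0$ from some $1-ax^2$ with $1.8\le a\le1.9$.
\end{itemize}
Since $Sf=-2u''/u$, we have $Sf<0$ outside $P$.

We take $\epsilon_0$ so small that the following holds. The interval $K=[f(v),v]$ is invariant and has length between $3/2$ and $2$. Its interior contains $P$, a repelling fixed point $p>0$, and $-p$. The inverse $\psi:\Int K\to(\rho,v)$ of the right branch satisfies $\psi^n\to p$ uniformly. This is possible because for the quadratic maps in p3, $\psi^3(K)\subset(0.33,0.77)$ and $\psi$ contracts $[0.33,0.77]$ into its interior.

A \emph{$p$-point} is a point of $K$ which reaches $p$ without meeting $P$. The $p$-points $\psi^n(-p)$ approach $p$ from both sides. We call $f$ \emph{admissible} if $v$ is a $p$-point.

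Admissible maps exist. Replace $(2x)^{-1/2}$ on $(0,2\rho)$ by a convex function as in p2. This defines an even function $g$ which vanishes on $P$ and is $C^1$ close to $x^2$. For $f=1-ax^2$ the number $f^2(1)+p$ is positive at $a=1.8$ and negative at $a=1.9$. So it vanishes for some $f=1-ag$.

We say that $f$ has \emph{small modifications} with some property if the following holds. For every neighbourhood $O$ of $P$ there are plateau maps with this property which equal $f$ outside $O$ and are arbitrarily $C^\infty$ close to $f$. The plateaus will only shrink. So any compact set disjoint from the current plateau can be \emph{frozen}: we never again change the map near it.

Fix a smooth convex function $u_*$ on $(0,1]$ with $u_*(s)=e^{1/s}$ near $0$, $u_*''>0$ on $(0,\frac12)$, and $u_*(s)=1-s$ on $[\frac12,1]$. Put $\varphi(s)=\int_0^su_*^{-2}$. This is a diffeomorphism from $(0,1)$ onto $(0,\infty)$.

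\begin{lemma}\label{piece}
Let $f$ be a plateau map, $0<\rho'<\rho$, and $O$ a neighbourhood of $P$. For $(w,t)$ near $(v,0)$ with $t>0$ there is a plateau map $g$, equal to $f$ outside $O$, with plateau $[-\rho',\rho']$ and plateau value $w$. As $(w,t)\to(v,0)$ we have $g\to f$ in $C^\infty$, and
$$
\frac{w-g(\rho'+s(\rho-\rho'))}{t}\to\varphi(s)
$$
in $C^1$ on compact subsets of $(0,1)$.
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be smooth, vanishing exactly on $(-\infty,0]$ and equal to $1$ on $[1,\infty)$. For small $y>0$ define $u_y=u$ to the right of $\rho+y+y^2$, and continue it to the left by $u_y''=\chi((x-\rho-y)/y^2)\,u''$. To the left of $\rho+y$ this gives an affine function $A(x_y-x)$, where $A\asymp y^{-2}e^{\beta/y}$ and $x_y=\rho+y+O(y^2)$. Put $L=x_y-\rho'$. On $(\rho',\rho+y]$ replace the affine function by $AL\,u_*((x-\rho')/L)$. This changes nothing to the right of $\rho'+L/2$.

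On $[\rho'+L/2,\rho+y+y^2]$ we have $u_y\ge c\,e^{\beta/y}$ and $|u_y^{(k)}|\le C_ky^{-2k}e^{\beta/y}$ for $k\ge1$. So the $k$-th derivative of $u_y^{-2}$ is $O(y^{-2k}e^{-2\beta/y})$ there. Further to the left, $u_y^{-2}$ is $(AL)^{-2}$ times a function bounded in $C^\infty$. Thus $u_y^{-2}$, extended by zero, tends to $|Df|$ in $C^\infty$ on $[0,2]$. Furthermore
$$
\int_{\rho'}^xu_y^{-2}=A^{-2}L^{-1}\varphi((x-\rho')/L)\qquad\text{for }\rho'<x\le\rho .
$$
The factor $A^{-2}L^{-1}$ is continuous in $y$ and tends to $0$. Choose $y$ so that it equals $t$.

The function $u_y''$ vanishes only on $[\rho'+L/2,\rho+y]$. To make it positive, add to $u_y$ a tiny multiple of a smooth function which equals $x^2$ near this interval and is supported in a slightly larger one. Integrate $-u_y^{-2}$ from the right, starting with the value $f(2)$. We get a plateau map whose plateau value $\tilde v$ tends to $v$. Finally add $(w-\tilde v)\zeta$, where $\zeta$ is a fixed even bump function, supported in $O$ and equal to $1$ near $P$. Conditions p1 and p2 persist, because they are open on the support of $\zeta'$.
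\end{proof}

If the map $g$ is admissible, then the \emph{piece} $(\rho',\rho)$ contains a $p$-point of $g$. Indeed, its image is an interval ending at $w$, and $p$-points accumulate there.

\begin{lemma}\label{entry}
Let $f$ be admissible and $\epsilon>0$. Then $f$ has small admissible modifications, with the same $K$, for which
\begin{itemize}
\item[1)] every interval of length $\epsilon$ in $K$ contains a $p$-point;
\item[2)] almost all of $K\setminus P$ is covered by disjoint intervals which the first entry map sends diffeomorphically onto $P$, with distortion at most $9$.
\end{itemize}
\end{lemma}

\begin{proof}
For any admissible map let $Z$ be the finite orbit of $v$, and $G$ the set of points which enter $P$. The set $Z$ contains $\partial K$ and $f(P)$. So $f^n$ maps each component of $K_n=K\setminus f^{-n}(Z)$ diffeomorphically onto a component $T$ of $K\setminus Z$.

The intervals $\psi^n(P)\subset G$ approach $p$ geometrically from both sides, and the endpoints of $T$ are $p$-points. Hence $G$ is thick in each $T$. Lemma \ref{thick} gives $\delta>0$ with $\lambda(G\cap K_n)\ge\delta\lambda(K_n)$ for all $n$. The sets $K_n$ decrease to $K\setminus G$, up to a countable set. So $G$ has full measure.

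Cover $K$ by finitely many intervals of length $\epsilon/2$. In each choose a subinterval which is mapped diffeomorphically into $P$ by some $f^n$, $n\ge 0$. Freeze the orbits of these subintervals before entry, and the orbit of $v$. Now apply Lemma \ref{piece} repeatedly with $w=v$, cutting off short pieces until the plateau is very small. Each of the images in the old plateau then contains a piece or its mirror image, hence a $p$-point. This gives 1).

We may assume that the new plateau is at most half as long as the old one, which $Z$ avoids. So the first entry branches extend diffeomorphically over the old plateau, and Lemma \ref{thick}(1) with $\kappa=1$ gives 2).
\end{proof}

Write $\|\cdot\|$ for the total variation norm and $\lambda_B$ for normalized Lebesgue measure on $B$.

\begin{lemma}\label{block}
Let $m$ be a compactly supported absolutely continuous probability measure, and let $\eta,\xi>0$. There is $\epsilon>0$ with the following property. Let $f$ be admissible. Suppose that the $\xi$-neighbourhood of $\operatorname{supp}m$ lies in $K\setminus P$, and that every point of $\operatorname{supp}m$ is within $\epsilon$ of a $p$-point. Let $B=[\rho',\rho]$ with $0<\rho'<\rho$, and let $\epsilon'>0$. Then $f$ has small admissible modifications $g$ with plateau $[-\rho',\rho']$ such that
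\begin{itemize}
\item[1)] the $p$-points of $g$ in $B$ are $\epsilon'$-dense in $B$;
\item[2)] there are a finite union $B'\subset\Int B$ of closed intervals and a map $\Gamma(x)=g^{n(x)}(x)$ on $B'$, with $n\ge1$ locally constant, such that $g^j(x)\notin[-\rho,\rho]$ for $1\le j\le n(x)$ and
$$\|\Gamma_*(\lambda_B|B')-m\|<\eta .$$
\end{itemize}
\end{lemma}

\begin{proof}
Assume $\eta<1$ and put $\sigma=\eta/10$. Let $\beta_\omega$ be the image of $\lambda_{(0,1)}$ under $\omega\varphi$. Choose $\omega>0$ so that $\|m*\beta_\omega-m\|<\eta/5$, and so that $\omega\varphi(1-\sigma)/\xi$ is small in terms of $\eta$. Choose $\epsilon<\xi/4$ so that a translation by at most $\epsilon$ changes $\beta_\omega$ by less than $\eta/5$.

Approximate $m$ weakly by $k$ equal atoms in its support, and move each atom to a nearby $p$-point $y_j$. For large $k$ we get
\begin{equation}\label{conv}
\Bigl\|\frac1k\sum_{j=1}^k\delta_{y_j}*\beta_\omega-m\Bigr\|<\frac{3\eta}5 .
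\end{equation}
We also require $|B|/k<\epsilon'$. Let $\Omega$ be the closed $\xi/2$-neighbourhood of $\operatorname{supp}m$. Freeze the orbits of the $y_j$ and the compact set $\{p\}\cup\bigcup_{n\ge0}\psi^n(\Omega)$. They are disjoint from $P=[-\rho,\rho]$.

Divide $B$ into $k$ equal pieces, to be removed from the plateau from right to left. Before step $j$ we have a map whose plateau value $\bar v$ reaches $p$ without meeting $P$. Let $\vartheta$ be the corresponding local inverse branch, with $\vartheta(p)=\bar v$. Freeze the images of a small closed neighbourhood of $\bar v$ along this orbit. For large $n$ the inverse branch $\Theta=\vartheta\circ\psi^n$ is defined on $(y_j-\xi/4,y_j+\xi/4)$. Choose the parity of $n$ so that $\Theta$ is decreasing, and apply Lemma \ref{piece} to the $j$-th piece with
$$
w=\Theta(y_j),\qquad t=\omega|\Theta'(y_j)| .
$$
This is allowed because $(w,t)\to(\bar v,0)$ as $n\to\infty$. The new plateau value passes through $y_j$ to $p$ without meeting $P$, so the induction can continue.

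Parametrize the piece affinely by $s\in(0,1)$, and put the part $\sigma\le s\le1-\sigma$ into $B'$. There define $\Gamma=\Theta^{-1}\circ g$. By Lemma \ref{thick}(1) with $\kappa=1$, the distortion of $\Theta$ on $[y_j,y_j+2\omega\varphi(1-\sigma)]$ is as close to $1$ as we like, by the choice of $\omega$. So for large $n$ the function $(\Gamma-y_j)/\omega$ is $C^1$ close to $\varphi$ on $[\sigma,1-\sigma]$. Hence $\Gamma$ sends the normalized Lebesgue measure of the piece, restricted to $B'$, to within $2\sigma+\eta/5=2\eta/5$ of $\delta_{y_j}*\beta_\omega$.

The orbit segments defining $\Gamma$ avoid $P$ after time $0$. Freeze them, together with the orbit of one $p$-point in the piece. After $k$ steps we have 1), and \eqref{conv} gives 2).
\end{proof}

\begin{proof}[Proof of Theorem C]
Start from an admissible map with a small plateau. Stage $k=1,2,\dots$ goes as follows.

Let $m_0$ be normalized Lebesgue measure on a compact subset of $\Int K\setminus P$ whose complement in $K$ has measure less than $2|P|$. Apply Lemma \ref{entry}, with $\epsilon\le1/k$ so small that Lemma \ref{block} can be used for $m_0$ with error $1/k$. From now on $P=[-\rho,\rho]$ is the plateau just obtained.

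Choose first entry branches $Z_1,\dots,Z_q\subset K\setminus P$ which cover $K$ up to measure $2|P|$. They contain no $p$-points, so $|Z_i|\le1/k$ and $Z_i\subset\Int K$. Freeze their orbits before entry, and let $e:\bigcup Z_i\to P$ be the entry map.

Put $N=kq$ and $\eta=1/(kN)$. Divide $[\rho/2,\rho]$ into equal intervals $B_1,\dots,B_N$, from right to left, and let $B_{N+1}=[\rho/4,\rho/2]$. For $1\le l\le N+1$ put $\lambda_l=\lambda_{B_l}$ and
$$
m_l=\frac{\sum_i|Z_i|\,((e|Z_i)^{-1})_*\lambda_l}{\sum_i|Z_i|} .
$$
Then $e_*m_l=\lambda_l$. Since $1\le\sum|Z_i|\le2$, the density of $m_l$ on $e^{-1}(B_l)$ lies in $[2N/9,36N]$ for $l\le N$, and is at most $72$ for $l=N+1$.

Apply Lemma \ref{block} to $B_1$ with target $m_0$ and error $1/k$. Then apply it successively to $B_{l+1}$ with target $m_l$ and error $\eta$, for $l=1,\dots,N$. The $p$-points needed in $\operatorname{supp}m_l$ are the $e$-preimages of those created in $B_l$ at the previous step, where we can take $\epsilon'$ as small as required. Call the resulting maps $\Gamma_l$, defined on $B_{l+1}'$ for $0\le l\le N$, and keep their orbit segments frozen. This ends the stage.

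We make the modifications so small that the maps converge in $C^\infty$ to a map $f$ satisfying p3. We also arrange that $K$ changes by less than $2^{-k}$ from the start of stage $k$ on, and that the compact subsets of $\Int K$ used above stay in $\Int K$. The plateaus, and the neighbourhoods in which we modify, shrink geometrically to $0$. So $f:K\to K$ is unimodal, $0$ is a flat critical point, and $Df\ne0$ and $Sf<0$ elsewhere. The maps $e$ and $\Gamma_l$ of every stage are given by iterates of $f$.

\smallskip
\noindent\emph{Claim. The map $f$ is ergodic and conservative.}
\smallskip

It suffices to show that a Borel set $E\subset K$ of positive measure with $f(E)\subset E$ has full measure. Then almost every orbit visits any given set of positive measure.

By the Borel--Cantelli Lemma some density point of $E$ lies in an interval $Z_i$ at all large stages. By the distortion bound, $\lambda_{N+1}(E^c)\to0$ as $k\to\infty$. Forward invariance gives, for $1\le l\le N$,
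$$
\lambda_l(E^c)\le m_l(E^c)\le\lambda_{l+1}(E^c)+\eta,\qquad m_0(E^c)\le\lambda_1(E^c)+1/k .
$$
So $m_0(E^c)\le\lambda_{N+1}(E^c)+2/k\to0$. As $\|m_0-\lambda_K\|\to0$, the claim follows.

\smallskip
\noindent\emph{Claim. The map $f$ has no acim.}
\smallskip

Suppose that $\mu=h\lambda$ is one. Then $h<\infty$ almost everywhere. The set $\{h>0\}$ is forward invariant up to a null set, so it has full measure. Fix $c$, independent of the stage, with $\int_K(72-ch)^+d\lambda\le1/4$.

We use the following form of Kac's inequality. Let $\Phi(x)=f^{n(x)}(x)$ on a set $V$, where $1\le n\le T$, and suppose $f^j(x)\notin V$ for $1\le j<n(x)$. Then
\begin{equation}\label{kac}
\Phi_*(\mu|V)\le\mu .
\end{equation}
Indeed, the sets $f^{-(T-j)}(\{n=j\}\cap\Phi^{-1}A)$, $1\le j\le T$, are disjoint subsets of $f^{-T}(A)$.

Consider a stage $k\ge4$. For a finite measure $m$ put $\Delta(m)=\|(m-cq\mu)^+\|$. This quantity is monotone and $1$-Lipschitz in $m$. Whenever \eqref{kac} holds, $\Delta(\Phi_*(m|V))\le\Delta(m)$.

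Each of the $q$ branches of $e$ satisfies $e_*(\mu|Z_i)\le\mu$. Since $m_{N+1}\le72\lambda$, the choice of $c$ gives $\Delta(\lambda_{N+1})\le1/4$. For $1\le l\le N$, inequality \eqref{kac} applies to $\Gamma_l$. It also applies to $e\circ\Gamma_l$ on the set where $\Gamma_l\in e^{-1}(B_l)$. Hence $\Delta(m_l)$ and $\Delta(\lambda_l)$ are both at most $\Delta(\lambda_{l+1})+\eta$. It follows that
$$
\Delta(m_l)\le\tfrac14+N\eta\le\tfrac12\qquad\text{for }1\le l\le N .
$$

On $e^{-1}(B_l)\cap\{cqh\le N/18\}$ the function $cqh$ is at most a quarter of the density of $m_l$. So this set has $m_l$-measure at most $2/3$. Using $N=kq$ and the upper bound $36N$ for the density, we get
$$
\lambda\bigl(e^{-1}(B_l)\cap\{h>k/(18c)\}\bigr)\ge\frac1{108N} .
$$
Summing over $l$ gives $\lambda\{h>k/(18c)\}\ge1/108$ for every $k\ge4$. This contradicts the finiteness of $h$.
\end{proof}

\section*{Appendix: The dissipative part}

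A set $W$ is wandering if the sets $f^{-n}(W)$, $n\ge0$, are pairwise disjoint. We use the following properties of the Hopf decomposition, valid up to null sets ([A, 1.1 and 1.3]). The set $X\setminus C$ is a countable union of wandering sets, and the density of $\sum_nf^n_*\lambda$ is finite on it. Furthermore $f(C)\subset C$, and almost every point of a set $E\subset C$ returns to $E$ infinitely often. The construction below is the familiar one of spreading a measure along the orbit of a wandering set.

\begin{propA}
Let $X$ be an interval or the circle, $f\in\cN(X)$, and define $C$ and $D$ as in Theorem A. Then $f$ preserves a $\sigma$-finite measure equivalent to $\lambda|D$, and every acim vanishes outside $C\cup D$.
\end{propA}

\begin{proof}
Images and preimages of null sets under $f$ are null. So we may assume that $f(C)\subset C$ holds exactly. By compactness $f$ maps $\bigcap f^n(X)$ onto itself, and therefore $f(D)=D$. Let $g:D\to D$ be a Borel right inverse of $f$. For a wandering set $W\subset D$, the measure
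$$
\sum_{n\ge1}g^n_*(\lambda|W)+\sum_{n\ge0}f^n_*(\lambda|W)
$$
is invariant, absolutely continuous and carried by $D$. The terms of the first sum are finite measures on the disjoint sets $f^{-n}(W)$, and the second sum has finite density. So the measure is $\sigma$-finite. Cover $D$ by countably many wandering sets and combine these measures as in section 4.

Now let $\mu$ be any acim. It vanishes outside $f^n(X)$, because the complement of this set has no preimage under $f^n$. Suppose that $\mu(f^{-1}(C)\setminus C)>0$. Then there is $E\subset C$ of finite measure such that the wandering set $W=f^{-1}(E)\setminus C$ has positive measure. For every $T$,
$$
\mu(E)\ge\sum_{n<T}\mu(f^{-n}W\cap f^{-T}E)=\sum_{j=1}^T\mu(W\cap f^{-j}E).
$$
By recurrence the right side tends to infinity, a contradiction. So $f^{-1}(C)\setminus C$ and all its preimages are $\mu$-null, and $\mu$ is carried by $C\cup D$.
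\end{proof}

\begin{thebibliography}{ABJ}
\bibitem[A]{A} J. Aaronson, \emph{An Introduction to Infinite Ergodic Theory}, Amer. Math. Soc., 1997.
\bibitem[AB]{AB} A. Avila, J. Bochi, \emph{Generic expanding maps without absolutely continuous invariant $\sigma$-finite measure}, Math. Res. Lett. 14 (2007).
\bibitem[ABJ]{ABJ} J. Al-Khal, H. Bruin, M. Jakobson, \emph{New examples of S-unimodal maps with a sigma-finite absolutely continuous invariant measure}, Discrete Contin. Dyn. Syst. 22 (2008).
\bibitem[AK]{AK} J. Auslander, Y. Katznelson, \emph{Continuous maps of the circle without periodic points}, Israel J. Math. 32 (1979) 375--381.
\bibitem[BC]{BC} L. Block, W. Coppel, \emph{Dynamics in One Dimension}, Lecture Notes in Math. 1513, Springer, 1992.
\bibitem[BH]{BH} H. Bruin, J. Hawkins, \emph{Examples of expanding $C^1$ maps having no $\sigma$-finite invariant measure equivalent to Lebesgue}, Israel J. Math. 108 (1998).
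\bibitem[BJ]{BJ} H. Bruin, M. Jakobson, \emph{New examples of topologically equivalent S-unimodal maps with different metric properties}, with an appendix by G. Levin, Contemp. Math. 469 (2008).
\bibitem[BJL]{BJL} H. Bruin, V. Jim\'enez L\'opez, \emph{On the Lebesgue measure of Li-Yorke pairs for interval maps}, Comm. Math. Phys. 299 (2010), arXiv:0911.1869.
\bibitem[CM]{CM} E. Coven, I. Mulvey, \emph{Transitivity and the centre for maps of the circle}, Erg. Th. \& Dyn. Sys. 6 (1986).
\bibitem[FG]{FG} E. de Faria, P. Guarino, \emph{There are no $\sigma$-finite absolutely continuous invariant measures for multicritical circle maps}, arXiv:2007.10444.
\bibitem[HK]{HK} F. Hofbauer, G. Keller, \emph{Some remarks on recent results about S-unimodal maps}, Ann. Inst. H. Poincar\'e 53 (1990) 413--425.
\bibitem[Ka]{Ka} Y. Katznelson, \emph{Sigma-finite invariant measures for smooth mappings of the circle}, J. Analyse Math. 31 (1977).
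\bibitem[Ko]{Ko} O. Kozlovski, \emph{Getting rid of the negative Schwarzian derivative condition}, Ann. of Math. 152 (2000) 743--762.
\bibitem[M1]{M1} M. Martens, \emph{The existence of $\sigma$-finite invariant measures, applications to real 1-dimensional dynamics}, arXiv:math/9201300.
\bibitem[M2]{M2} M. Martens, \emph{Distortion results and invariant Cantor sets of unimodal maps}, Erg. Th. \& Dyn. Sys. 14 (1994).
\bibitem[MS]{MS} W. de Melo, S. van Strien, \emph{One-Dimensional Dynamics}, Springer, 1993.
\bibitem[O]{O} D. S. Ornstein, \emph{On invariant measures}, Bull. Amer. Math. Soc. 66 (1960) 297--300.
\bibitem[PR]{PR} F. Przytycki, J. Rivera-Letelier, \emph{Statistical properties of topological Collet-Eckmann maps}, Ann. Sci. \'Ec. Norm. Sup. 40 (2007).
\bibitem[RS]{RS} J. Rivera-Letelier, W. Shen, \emph{Statistical properties of one-dimensional maps under weak hyperbolicity assumptions}, arXiv:1004.0230.
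\bibitem[SU]{SU} H. Sumi, M. Urba\'nski, \emph{Measures and dimensions of Julia sets of semi-hyperbolic rational semigroups}, arXiv:0811.1809.
\bibitem[SV]{SV} S. van Strien, E. Vargas, \emph{Real bounds, ergodicity and negative Schwarzian for multimodal maps}, J. Amer. Math. Soc. 17 (2004) 749--782; erratum, 20 (2007) 267--268.
\end{thebibliography}

\end{document}
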